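# Sharp convergence rates for Darcy's law in random porous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantitative homogenization of the Stokes system with no-slip condition in random porous media whose solid fraction is of order one. In bounded domains of any dimension $d\ge2$, the error in energy norm is $O(\sqrt\varepsilon)$ with stretched exponential moments, and this rate is sharp. We also prove central-limit scaling for averages of the velocity corrector, and we construct a stationary pressure corrector for $d\ge3$. The results cover overlapping Poisson balls at every subcritical intensity and the infinite cluster of supercritical site percolation.

## 1. Introduction

We consider
$$-\Delta u_\varepsilon+\nabla p_\varepsilon=f,\quad \operatorname{div}u_\varepsilon=0\ \text{ in }\Omega\setminus\varepsilon O,\qquad u_\varepsilon=0\ \text{ on }\varepsilon O\cup\partial\Omega. \tag{1.1}$$

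### Previous results

For periodic $O$, convergence to Darcy's law is due to Tartar [Ta] and Allaire [Al]. Marušić-Paloka and Mikelić [MM] obtained the rate $\varepsilon^{1/6}$ for $d=2$. Shen [Sh] obtained the sharp rate $\sqrt\varepsilon$, which Lozinski [Lo] extended to rough data and Lipschitz cells. Wolf [Wo] treated localized perturbations of a periodic array, with rate $\varepsilon$ when there is no boundary layer.

For stationary random $O$, Beliaev and Kozlov [BK] proved Darcy's law in 1996, without a rate. To my knowledge no rate has been obtained in this regime since. Giunti [Gi] treats dilute random holes of size $\varepsilon^\alpha$, $1<\alpha<3$, and indicates an algebraic rate there. The quantitative theory of Duerinckx and Gloria [DG] concerns freely moving particles, for which the limit is a Stokes system.

### Setting

Let $d\ge2$. Distances are measured in the maximum norm. We write $Q_r(x)=x+[-r,r]^d$ and $Q_r=Q_r(0)$. For a cube $Q$, $\lambda Q$ is its concentric dilate and $\langle\cdot\rangle_Q$ is the average over it.

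The *cells* are $\square_z=z+[0,1]^d$, $z\in\mathbb Z^d$. Fix an integer $m\ge1$. The *voxels* are the cubes $m^{-1}\square_z$. A *chain* is a sequence of voxels in which consecutive ones share a face.

Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d. and let $\omega'$ be an independent copy. A superscript $z$ means that $\omega_z$ has been replaced by $\omega'_z$. "Stationary" means covariant under $\mathbb Z^d$-shifts of $\omega$.

The medium consists of two stationary measurable random sets: a closed set $O$, and a union of voxels $\mathcal B$, the *backbone*, whose interior is disjoint from $O$. Consider the union of the voxels that are contained neither in $\mathcal B$ nor in $O$. Its connected components are called *pockets*. For $n\in\mathbb N$, the cube $Q_n(z)$ is *regular* if:

* $|O\cap Q_n(z)|\ge1$ and $Q_n(z)$ contains a backbone voxel;
* any two backbone voxels in $Q_n(z)$ are joined by a chain in $\mathcal B\cap Q_{2n}(z)$;
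* every pocket meeting $Q_n(z)$ lies in $Q_{2n}(z)$.

Let $I_z$ be the least integer $n\ge1$ such that $(O,\mathcal B)$ and $(O^z,\mathcal B^z)$ agree outside $Q_n(z)$. We assume that, for some $C_0,\gamma>0$ and all $n$,
$$\mathbb P(Q_n\text{ is not regular})+\mathbb P(I_0>n)\le C_0e^{-n^\gamma}. \tag{H}$$

Section 7 verifies (H) for the following media.

1. **Poisson balls.** $O$ is the union of unit balls centred at the points of a Poisson process of any intensity $0<\lambda<\lambda_c$, where $\lambda_c$ is the percolation threshold of the balls.
2. **Separated particles.** $O$ is a finite-range function of $\omega$ with positive volume fraction. It consists of particles of arbitrary shape, with bounded diameters and mutual distances bounded below.
3. **Percolation.** The fluid occupies the cells of the infinite cluster of site percolation with any $p\in(p_c,1)$. For $d\ge3$ the solid may percolate too.

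### Results

Write $\|X\|_q$ for the $L^q(\mathbb P)$ norm. We write $X\preceq b$ if $\|X\|_q\le Cq^Cb$ for all $q\ge1$. Equivalently, $X/b$ has a stretched exponential tail. Set
$$\mu(r)=\begin{cases}\sqrt{\log(2+r)},&d=2,\\ 1,&d\ge3,\end{cases}\qquad \mathcal V=\{v\in H^1_{\rm loc}(\mathbb R^d)^d: v=0\text{ a.e. on }O\}.$$
Let $\mathcal H$ be the space of stationary divergence-free $v\in\mathcal V$ with $\mathbb E\|v\|^2_{H^1(\square_0)}<\infty$.

**Theorem A.** *Assume (H). For each $j\in\{1,\dots,d\}$ there is a unique $w_j\in\mathcal H$ such that*
$$\mathbb E\int_{\square_0}\nabla w_j:\nabla v=\mathbb E\int_{\square_0}e_j\cdot v\qquad(v\in\mathcal H). \tag{1.2}$$
*The matrix defined by $Ae_j=\mathbb E\int_{\square_0}w_j$ is symmetric and positive definite. There is a pressure $\pi_j\in L^2_{\rm loc}$, vanishing off $\mathcal B$, such that almost surely*
$$\int\nabla w_j:\nabla\varphi-\int\pi_j\operatorname{div}\varphi=\int e_j\cdot\varphi \tag{1.3}$$
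*for all compactly supported $\varphi\in\mathcal V$ with $\operatorname{div}\varphi=0$ off $\mathcal B$. For all $z$ and all deterministic compactly supported $k\in L^2(\mathbb R^d)^d$,*
$$\|w_j\|_{H^1(\square_z)}\preceq1,\qquad \|\pi_j\|_{L^2(\square_z)}\preceq\mu(|z|),\qquad \int k\cdot(w_j-\mathbb Ew_j)\preceq\|k\|_{L^2}. \tag{1.4}$$
*In particular $\langle w_j\rangle_{Q_n}-Ae_j\preceq n^{-d/2}$. For $d\ge3$, $\pi_j$ can be chosen stationary.*

Let $\Omega$ be a smooth bounded domain and $f\in C^\infty(\overline\Omega)^d$. We solve (1.1) weakly in the space of divergence-free $H^1_0(\Omega)$ fields that vanish a.e. on $\varepsilon O$. No obstacle is removed near $\partial\Omega$. Let $\bar p$ solve Darcy's problem
$$g=f-\nabla\bar p,\qquad \operatorname{div}(Ag)=0\text{ in }\Omega,\qquad n\cdot Ag=0\text{ on }\partial\Omega,$$
and put $\mathcal R_\varepsilon=\varepsilon^{-2}u_\varepsilon-g_j\,w_j(\cdot/\varepsilon)$, with summation over $j$.

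**Theorem B.** *Assume (H). Let $\tau=\sqrt\varepsilon$ in general, and $\tau=\varepsilon\mu(1/\varepsilon)$ if $g$ has compact support in $\Omega$. The following hold for all sufficiently small $\varepsilon$.*

*(a) For every $s\in[1,2)$,*
$$\varepsilon\|\nabla\mathcal R_\varepsilon\|_{L^2(\Omega)}+\|\mathcal R_\varepsilon\|_{L^s(\Omega)}\preceq\tau,\qquad \|\mathcal R_\varepsilon\|_{L^2(\Omega)}\preceq\tau|\log\varepsilon|^C.$$

*(b) For every smooth domain $\Omega'\Subset\Omega$ there is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le Ce^{-\varepsilon^{-c}}$ such that*
$$\mathbf 1_{\mathcal G}\inf_{c'\in\mathbb R}\|p_\varepsilon-\bar p-c'\|_{L^2(\Omega'\cap\varepsilon\mathcal B)}\preceq\tau.$$

*(c) For Poisson balls, if $g\not\equiv0$ on $\partial\Omega$, then $\mathbb E\,\varepsilon\|\nabla\mathcal R_\varepsilon\|_{L^2(\Omega)}\ge c\sqrt\varepsilon$.*

The pressure is estimated only on the backbone, since (H) allows cusps and sealed cavities inside pockets. Poisson balls with $\lambda\ge\lambda_c$ are not covered.

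### Method

Wolf's idea [Wo] is that a local change of the perforations changes the corrector by a field of finite energy. One obtains this field by a cut-off, a local solution of the divergence equation, and the Lax–Milgram lemma. We apply this idea with a random background, the defect being one resampled variable (Lemma 7).

We then sum the effects of all defects by a concentration inequality, following Gloria and Otto [GO], and close the estimate by the buckling argument of [JO, DG]. Two tools handle the degenerate geometry: cut-offs that are constant on pockets, and a weighted energy estimate (Lemma 6). The latter combines Widman's hole filling with weights of Coifman–Rochberg type. Cell-averaged pressures are also used in [Lo], and stream functions near the boundary in [MM].

Constants $C,c$ never depend on $q$, $z$, $\varepsilon$ or the parameter $T$ below. The letter $a$ denotes an exponent that depends only on $d$ and may change from line to line.

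## 2. Local tools

Let $R_z$ be the least integer $r\ge2$ such that $Q_n(z)$ is regular for all $n\ge r$, and let $N_z=Q_{5R_z}(z)$. By (H), $R_z\preceq1$ and $I_z\preceq1$.

The relation $\preceq$ is stable under sums, finite products and positive powers. If $X\preceq1$, then $\mathbf 1_{X\ge t}\preceq(1+t)^{-k}$ for each fixed $k$. We use this to sum over cubes of random size; no independence is needed.

Poincaré's inequality for functions vanishing on a set of measure at least one gives
$$\|v\|_{L^2(Q_n(z))}\le Cn^a\|\nabla v\|_{L^2(Q_n(z))}\qquad(v\in\mathcal V,\ n\ge R_z). \tag{2.1}$$
Since $x\in N_z$ implies $R_z\ge c(1+|x-z|)$, we have the deterministic bound
$$\sum_zR_z^{-d-1}\mathbf 1_{N_z}\le C. \tag{2.2}$$
Hence, for functions $v_z$ supported in $N_z$ and for $v\in\mathcal V$,
$$\Big|\sum_zv_z\Big|^2\le C\sum_zR_z^{d+1}|v_z|^2,\qquad \sum_zR_z^{-a}\|v\|^2_{H^1(\square_z)}\le C\|\nabla v\|_{L^2}^2. \tag{2.3}$$

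### Divergence and pressure

A *backbone field in $N$* is a finite sum of vector fields, each belonging to $H^1_0$ of a box formed by one voxel, or two adjacent voxels, of $\mathcal B\cap N$. Such fields lie in $\mathcal V$.

**Lemma 1.** *Let $n\ge R_z$. Suppose $u\in L^2$ vanishes off $\mathcal B\cap Q_n(z)$ and $\int u=0$. Then $u=\operatorname{div}b$ for a backbone field $b$ in $Q_{2n}(z)$ with $\|b\|_{H^1}\le Cn^a\|u\|_{L^2}$.*

*Proof.* On a box, every mean-zero $L^2$ function is the divergence of an $H^1_0$ field with controlled norm [Ga, Theorem III.3.1]. Using this in each voxel, we reduce to $u$ constant on voxels. Using it in pairs of adjacent voxels, we move the mass of each voxel along a chain to one fixed voxel. There are at most $Cn^d$ chains, each of length at most $Cn^d$. ∎

Let $\rho_z$ be the normalized indicator of the backbone voxel whose centre is nearest to $z$. Join the voxels of $\rho_z$ and $\rho_{z+e_i}$ by a shortest backbone chain within the smallest cube $Q_n(z)$ in which this is possible. Break all ties lexicographically. Summing fixed two-voxel fields along this chain gives stationary fields $b_{z,i}$, supported in $Q_{4R_z}(z)$, with
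$$\operatorname{div}b_{z,i}=\rho_{z+e_i}-\rho_z,\qquad \|b_{z,i}\|_{H^1}\le CR_z^a.$$
Changing the medium outside $N_z$ does not change $\rho_z$ or $b_{z,i}$.

The hat functions $H_z(x)=\prod_i(1-|x_i-z_i|)_+$ form a partition of unity. Define $H_{z,i}$ by replacing the $i$-th factor by $\mathbf 1_{[z_i,z_i+1]}(x_i)$. Then $\partial_iH_z=H_{z-e_i,i}-H_{z,i}$. The *coarse version* of a function $p$ on $\mathcal B$ is
$$P=\sum_zP_zH_z,\qquad P_z=\int p\rho_z.$$

**Lemma 2.** *If $|\int p\operatorname{div}b|\le\Gamma\|b\|_{H^1}$ for all backbone fields $b$ in $N_z$, then*
$$\|\nabla P\|_{L^\infty(\square_z)}+\|p-P\|_{L^2(\mathcal B\cap\square_z)}\le CR_z^a\Gamma.$$

*Proof.* Let $c$ be the mean of $p$ on $F=\mathcal B\cap Q_{R_z+2}(z)$. Lemma 1, applied to $(p-c)\mathbf 1_F$, gives $\|p-c\|_{L^2(F)}\le CR_z^a\Gamma$. For each vertex $y$ of $\square_z$, $\rho_y$ is supported in $F$, so $|P_y-c|\le CR_z^a\Gamma$. ∎

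### Adapted cut-offs

Let $x_K$ be the lexicographically first vertex of a pocket $K$. For Lipschitz $\eta$, let $\tilde\eta$ be the continuous function that is multilinear on each voxel and has the following values at voxel vertices $x$: it equals $\eta(x_K)$ if $x$ lies in a pocket $K$, and $\eta(x)$ otherwise. Then $\tilde\eta$ is constant on each pocket, so
$$v\cdot\nabla\tilde\eta=0\quad\text{a.e. off }\mathcal B\qquad(v\in\mathcal V). \tag{2.4}$$
For $n\ge R_z$, the values of $\tilde\eta$ on $Q_n(z)$ are convex combinations of values of $\eta$ on $Q_{2n}(z)$. In particular,
$$|\tilde\eta-\eta|+|\nabla\tilde\eta|\le CR_z\|\nabla\eta\|_{L^\infty(N_z)}\quad\text{on }Q_1(z). \tag{2.5}$$

### Concentration and good cubes

We use the moment form of the Efron–Stein inequality [BBLM, Theorem 2]: for $q\ge2$ and $\Phi\in L^q(\mathbb P)$,
$$\|\Phi-\mathbb E\Phi\|_q\le C\sqrt q\,\Big\|\Big(\sum_z|\Phi^z-\Phi|^2\Big)^{1/2}\Big\|_q. \tag{2.6}$$
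The case of infinitely many variables follows from the finite case by conditioning and martingale convergence. By the inequalities of Minkowski and Young, for deterministic $(\kappa_y)$,
$$\Big\|\Big(\sum_z\Big|\sum_y\kappa_yY_{yz}\Big|^2\Big)^{1/2}\Big\|_q\le C\|\kappa\|_{\ell^2}\sup_{y,z}(1+|y-z|)^{d+1}\|Y_{yz}\|_q. \tag{2.7}$$

Let $R(x)=R_z$ on $\square_z$. Fix a large $K=K(d)$ and put $M=3^d(\mathbb ER_0^K+1)$. A cube $Q=Q_r(x)$, with real $r$ and $x$, is *good* if $r\ge r_0$ and $\langle R^K\rangle_{Q'}\le M$ for every cube $Q'\supset Q$. The constant $r_0\ge2$ is fixed in Section 3. Every cube containing a good cube is good. Let $r_*(z)$ be the least integer $r$ such that $Q_r(z)$ is good.

**Lemma 3.** $r_*(z)\preceq1$.

*Proof.* Suppose $R_y\ne R_y^z$ and let $n=\max(R_y,R_y^z)-1$. Then $Q_n(y)$ is regular in exactly one of the two media. Its regularity depends only on the medium in $Q_{2n+1}(y)$. Hence
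$$|R_y^K-(R_y^z)^K|\le(R_y+R_y^z)^K\mathbf 1_{|y-z|\le2(R_y+R_y^z)+I_z}\preceq(1+|y-z|)^{-d-1}.$$
By (2.6) and (2.7), $\langle R^K\rangle_{Q_k}-\mathbb ER_0^K\preceq k^{-d/2}$. So this difference exceeds $1$ with probability at most $Ce^{-k^c}$. If it is at most $1$ for all integers $k\ge n$, and $n\ge r_0$, then $Q_n$ is good. A union bound concludes the proof. ∎

## 3. Deterministic estimates for a penalized system

For $T\ge1$ put
$$B(v,\varphi)=\int\nabla v:\nabla\varphi+T^{-1}v\cdot\varphi+T\operatorname{div}v\operatorname{div}\varphi.$$
Let $|v|_T^2$ be the integrand of $B(v,v)$, and let $\|v\|_{T,N}^2=\int_N|v|_T^2$. In this section $v\in\mathcal V$ satisfies
$$B(v,\varphi)=\int F:\nabla\varphi+T^{1/2}h\operatorname{div}\varphi \tag{3.1}$$
for all compactly supported $\varphi\in\mathcal V$. Let $E$ and $S$ be functions that are constant on cells, with values
$$E_z=\|v\|_{T,\square_z}^2,\qquad S_z\ge\int_{\square_z}|F|^2+h^2.$$

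Let $p=-T\operatorname{div}v+T^{1/2}h$, with coarse version $P$. We have $\int p\operatorname{div}b=\int(\nabla v-F):\nabla b+T^{-1}v\cdot b$ and $T^{-1/2}|p|\le|v|_T+|h|$. So Lemma 2 gives
$$\big\||\nabla P|+T^{-1/2}|P|\big\|_{L^\infty(\square_z)}+\|p-P\|_{L^2(\mathcal B\cap\square_z)}\le CR_z^a\Big(\int_{N_z}E+S\Big)^{1/2}. \tag{3.2}$$
Define $s_\pm$ by $1/s_\pm=\frac12\mp\frac1{4d}$, and fix $s_0\in(s_-,2)$.

**Lemma 4.** *Let $r_0$ be large and let $Q=Q_r(x)$ be good. Put $X=\langle E+S\rangle_{4Q}^{1/2}$, $Y=\langle S\rangle_{4Q}^{1/2}$ and $\bar P=\langle P\rangle_{3Q}$. Then, with $C$ independent of $r_0$,*
$$\langle E\rangle_Q\le CX\Big(Y+r^{-1/2}X+r^{-1}\langle|P-\bar P|^{s_+}\rangle_{3Q}^{1/s_+}+T^{-1/2}|\bar P|\Big), \tag{3.3}$$
$$\langle|\nabla P|^{s_-}\rangle_{3Q}^{1/s_-}+T^{-1/2}|\bar P|\le C\langle(E+S)^{s_0/2}\rangle_{4Q}^{1/s_0}\le CX. \tag{3.4}$$

*Proof.* All sums run over the cells meeting $3Q$. These satisfy $\sum R_z^K\le C|Q|$. Hence $R_z\le Cr^{d/K}\le r/100$ and $N_z\subset4Q$.

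Since $E+S$ is constant on cells and $s_0\le2$, we have $(\int_{N_z}E+S)^{s_0/2}\le\int_{N_z}(E+S)^{s_0/2}$. By (3.2) and Hölder's inequality, with $K$ large, the left side of (3.4) is at most
$$C\Big(|Q|^{-1}\sum_zR_z^{-d-1}\int_{N_z}(E+S)^{s_0/2}\Big)^{1/s_0}.$$
Now (2.2) gives (3.4).

Take $0\le\eta\le1$, equal to $1$ on $\frac43Q$ and to $0$ off $\frac53Q$, with $|\nabla\eta|\le C/r$. Then $\tilde\eta=1$ on the cells meeting $Q$, and $\tilde\eta=0$ off $2Q$. Test (3.1) with $\tilde\eta v$ and use $\int\operatorname{div}(\tilde\eta v)=0$:
$$\begin{aligned}\int\tilde\eta|v|_T^2={}&\int\tilde\eta\,(F:\nabla v+T^{1/2}h\operatorname{div}v)-\bar P\int\tilde\eta\operatorname{div}v\\&+\int\big[(F-\nabla v):(v\otimes\nabla\tilde\eta)+(p-P)\,v\cdot\nabla\tilde\eta\big]+\int(P-\bar P)\,v\cdot\nabla\tilde\eta.\end{aligned}$$
The first two terms are at most $C|Q|X(Y+T^{-1/2}|\bar P|)$. By (2.1), (2.4), (2.5), (3.2) and (2.2), the third is at most
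$$Cr^{-1}\sum_zR_z^a\int_{N_z}(E+S)\le Cr^{-1}\big(\max_zR_z^{a+d+1}\big)|Q|X^2\le Cr^{-1/2}|Q|X^2.$$
The fourth is at most
$$Cr^{-1}\Big(\sum_zR_z^a\|P-\bar P\|^2_{L^2(\square_z)}\Big)^{1/2}|Q|^{1/2}X,$$
and Hölder's inequality gives (3.3). ∎

**Lemma 5 (hole filling).** *For each $\delta>0$ there are $\beta>0$, $r_0$ and $C$ with the following property. If $Q$ is good and $Z$ is a measurable set with $|Z\cap4Q|\le\beta|Q|$, then*
$$\int_QE\le\delta\int_{4Q}E+C\int_{4Q\setminus Z}E+C\int_{4Q}S. \tag{3.5}$$

*Proof.* By the Sobolev–Poincaré inequality and (3.4), the last two terms in the bracket of (3.3) are at most
$$C\langle(E+S)^{s_0/2}\rangle_{4Q}^{1/s_0}\le C\big(\beta^{1/s_0-1/2}X+\langle E\mathbf 1_{Z^c}\rangle_{4Q}^{1/2}+Y\big).$$
Take $\beta$ small and $r_0$ large, and apply Young's inequality. ∎

We fix $\delta=1/(2n_d)$, where $n_d$ is the dimensional overlap constant in the proof of Lemma 6. This fixes $\beta$ and $r_0$.

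Let $l=\max(4,4\beta^{-1/d})$ and $\varrho\ge r_*:=r_*(0)$. Apply (3.5) with $Z=Q_\varrho$ and $4Q=Q_{l\varrho}$, and add $C\int_ZE$ to both sides. This gives $\int_{Q_\varrho}E\le\vartheta\int_{Q_{l\varrho}}E+C\int_{Q_{l\varrho}}S$ with $\vartheta<1$. Iterating, we obtain $\alpha\in(0,d)$ such that
$$E_0\le C(r_*/r)^\alpha\int_{Q_r}E+C\int_{Q_r}S\qquad(r\ge1). \tag{3.6}$$
For $r<r_*$ this inequality is trivial.

For locally bounded $\xi\ge0$, let
$$\mathcal M\xi(x)=\sup\{\langle\xi\rangle_Q: Q\text{ good},\ x\in\operatorname{int}Q\}.$$

**Lemma 6 (weighted energy estimate).** *There are $\theta\in(0,1)$ and $C$ such that, if $v\in H^1(\mathbb R^d)$ and $\int S<\infty$, then for every $\xi$*
$$\int(\mathcal M\xi)^\theta E\le C\int(\mathcal M\xi)^\theta S.$$

*Proof.* Let $Z_t$ be the open set $\{\mathcal M\xi>t\}$. We claim that there are $\nu,\vartheta\in(0,1)$ such that
$$\int_{Z_t}E\le\vartheta\int_{Z_{\nu t}}E+C\int_{Z_{\nu t}}S\qquad(t>0). \tag{3.7}$$
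If $Z_{\nu t}=\mathbb R^d$, this follows from the energy estimate $\int E\le\int S$.

Otherwise let $r(x)=\frac1{10}\operatorname{dist}(x,Z_{\nu t}^c)$. Choose a maximal family of points $x_i\in Z_t$ such that the cubes $Q_{r(x_i)/4}(x_i)$ are disjoint. Since $r$ is $\frac1{10}$-Lipschitz, the cubes $Q^i=Q_{r(x_i)}(x_i)$ cover $Z_t$, and the cubes $4Q^i\subset Z_{\nu t}$ overlap at most $n_d$ times.

Take $\nu\le20^{-d}$. Each $x\in Z_t$ lies in a good cube $Q'$, of half-side $\varrho$ say, with $\langle\xi\rangle_{Q'}>t$. Then $Q_{20\varrho}(x)$ is good, and the average of $\xi$ over it exceeds $\nu t$. So $r(x)\ge2\varrho$ and $Q'\subset Q_{r(x)}(x)$.

It follows that each $Q^i$ is good, and that $Z_t\cap4Q^i$ is covered by cubes $Q'\subset11Q^i$ with $\langle\xi\rangle_{Q'}>t$. The interior of the good cube $11Q^i$ meets $Z_{\nu t}^c$, so $\langle\xi\rangle_{11Q^i}\le\nu t$. Vitali's covering lemma gives
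$$|Z_t\cap4Q^i|\le Ct^{-1}\int_{11Q^i}\xi\le C\nu|Q^i|\le\beta|Q^i|$$
for small $\nu$. Summing (3.5) over $i$ yields
$$\int_{Z_t}E\le\tfrac12\int_{Z_{\nu t}}E+C\int_{Z_{\nu t}\setminus Z_t}E+C\int_{Z_{\nu t}}S.$$
Adding $C\int_{Z_t}E$ to both sides proves (3.7).

Integrate (3.7) against $\theta t^{\theta-1}dt$ over $(0,N)$:
$$\int\min(\mathcal M\xi,N)^\theta E\le\vartheta\nu^{-\theta}\int\min(\mathcal M\xi,N)^\theta E+C\nu^{-\theta}\int(\mathcal M\xi)^\theta S.$$
The left side is finite. Choose $\theta$ with $\vartheta\nu^{-\theta}<1$, absorb, and let $N\to\infty$. ∎

**Local sources.** Let $\ell_y$ be linear functionals on $\mathcal V$ with $|\ell_y(\varphi)|\le C\kappa_yR_y^a\|\varphi\|_{T,N_y}$. By (2.1) and the Riesz representation theorem, $\ell_y$ has the form of the right side of (3.1), with data supported in $N_y$ and of $L^2$ norm at most $C\kappa_yR_y^a$. By (2.3), for the source $\sum_y\ell_y$ we may therefore take
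$$S_x=C\sum_y\mathbf 1_{\square_x\subset N_y}R_y^a\kappa_y^2\ \preceq\ \sum_y(1+|x-y|)^{-d-1}\kappa_y^2. \tag{3.8}$$

## 4. Defects and fluctuations

### The penalized corrector

If $\chi>0$ and $|\nabla\chi|\le c\chi/T$, then $B(v,\chi v)\ge\frac12\int\chi|v|_T^2$. Testing with truncated exponential weights shows that the Lax–Milgram solution in $\mathcal V\cap H^1(\mathbb R^d)$ with force $e_j\mathbf 1_{\square_y}$ decays exponentially away from $y$. Summing over $y$ gives $w=w_{j,T}\in\mathcal V$ with
$$B(w,\varphi)=\int e_j\cdot\varphi\quad(\varphi\in\mathcal V\text{ compactly supported}),\qquad \sup_z\|w\|_{T,\square_z}\le C_T, \tag{4.1}$$
where $C_T$ is deterministic. Testing with a decaying exponential weight shows that (4.1) determines $w$, so $w$ is stationary. It is measurable, because each summand is the limit as $k\to\infty$ of the unconstrained solutions for the form $B+k\int_Ov\cdot\varphi$.

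In Sections 4 and 5, $E$, $p=-T\operatorname{div}w$ and $P$ refer to $w$. Section 3 applies with $h=0$, and with $S_x\preceq1$ by (3.8).

Let $v\in\mathcal V$ be stationary with $\mathbb E\|v\|^2_{H^1(\square_0)}<\infty$, and test (4.1) with $H_0v$. The terms containing $\nabla H_0$ have zero expectation, by stationarity and $\sum_zH_z=1$. Thus
$$\mathbb E\int_{\square_0}\nabla w:\nabla v+T^{-1}w\cdot v+T\operatorname{div}w\operatorname{div}v=\mathbb E\int_{\square_0}e_j\cdot v. \tag{4.2}$$
As in (2.2), $\mathbb E[R_0^{-d-1}\|w\|^2_{T,N_0}]\le C\,\mathbb EE_0$. Taking $v=w$ and using (2.1), we get $\mathbb EE_0\le C(\mathbb EE_0)^{1/2}$. Hence
$$\mathbb EE_0+\mathbb E\big[R_0^a\|w\|_{T,N_0}\big]\le C. \tag{4.3}$$

### One defect

Let $n_z=I_z+R_z+R_z^z\preceq1$ and $\hat N_z=Q_{14n_z}(z)$.

**Lemma 7.** *There is $\hat w^z\in\mathcal V$, equal to $w^z$ off $\hat N_z$, such that $\hat w^z-w\in H^1(\mathbb R^d)$ and*
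$$\|\hat w^z\|_{T,\hat N_z}\le\Xi_z,\qquad |B(\hat w^z-w,\varphi)|\le\Xi_z\|\varphi\|_{T,\hat N_z}\quad(\varphi\in\mathcal V\cap H^1(\mathbb R^d)),$$
*where $\Xi_z=Cn_z^a(1+\|w^z\|_{T,\hat N_z})$.*

*Proof.* Write $n=n_z$. Take $0\le\eta\le1$, equal to $1$ on $Q_{2n}(z)$ and to $0$ off $Q_{3n}(z)$. Then $\tilde\eta=1$ on $Q_n(z)$, $\tilde\eta=0$ off $Q_{7n}(z)$, and $|\nabla\tilde\eta|\le C$.

For $v\in\mathcal V$, the function $u=v\cdot\nabla\tilde\eta$ vanishes off $\mathcal B\setminus Q_n(z)$, and this set is contained in $\mathcal B^z$. Lemma 1 in the resampled medium gives $b\in\mathcal V^z$, supported in $\hat N_z$, with $\operatorname{div}b=u-(\int u)\rho_z^z$. Put $Jv=(1-\tilde\eta)v+b\in\mathcal V^z$. Then $Jv=v$ off $\hat N_z$, and
$$\operatorname{div}Jv=(1-\tilde\eta)\operatorname{div}v+\Big(\int\tilde\eta\operatorname{div}v\Big)\rho_z^z.$$
Together with (2.1), this gives $\|Jv\|_{T,\hat N_z}\le Cn^a\|v\|_{T,\hat N_z}$, uniformly in $T$.

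Exchanging the two media gives a map $J':\mathcal V^z\to\mathcal V$ with the same properties. Let $\hat w^z=J'w^z$. For compactly supported $\varphi\in\mathcal V$, equation (4.1) in the two media gives
$$B(\hat w^z-w,\varphi)=B(J'w^z,\varphi)-B(w^z,J\varphi)+\int e_j\cdot(J\varphi-\varphi).$$
The integrands on the right cancel off $\hat N_z$. This and (2.1) prove the asserted bound for such $\varphi$.

By truncation we may take $\varphi=e^{-\lambda|x|}(\hat w^z-w)$. Letting $\lambda\downarrow0$ shows that $\hat w^z-w\in H^1(\mathbb R^d)$. The bound then extends to $\mathcal V\cap H^1(\mathbb R^d)$ by density. ∎

### Summing over defects

Put $\Lambda(q)=1+\|E_0^{1/2}\|_q$. By (4.1), $\Lambda(q)\le1+C_T$. Consider finite sums $\Phi=\sum_y\Phi_y$, where each $\Phi_y$ is one of
$$\int_{\square_y}k\cdot w,\qquad k_yT^{-1/2}P_y,\qquad k_y(P_{y+e_i}-P_y),$$
with $k$ and $k_y$ deterministic. Let $\kappa_y=\|k\|_{L^2(\square_y)}$ in the first case and $\kappa_y=|k_y|$ in the other two.

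**Lemma 8.** *We have $|\mathbb E\Phi|\le C\|\kappa\|_{\ell^1}$ and $\|\Phi-\mathbb E\Phi\|_q\le Cq^C\Lambda(Cq)\|\kappa\|_{\ell^2}$.*

*Proof.* We have $T^{-1/2}P_y=-T^{1/2}\int\rho_y\operatorname{div}w$. Testing (4.1) with $b_{y,i}$ gives
$$P_{y+e_i}-P_y=\int\nabla w:\nabla b_{y,i}+(T^{-1}w-e_j)\cdot b_{y,i}.$$
So in each case $\Phi_y=c_y+\ell_y(w)$, where $\ell_y$ is linear and
$$|c_y|\le C\kappa_yR_y^a,\qquad|\ell_y(\varphi)|\le C\kappa_yR_y^a\|\varphi\|_{T,N_y}\quad(\varphi\in\mathcal V).$$
The first assertion follows from (4.3).

For the second we may assume $q\ge2/\theta$. Write
$$\Phi^z-\Phi=\sum_y\big[\Phi_y^z-c_y-\ell_y(\hat w^z)\big]+\sum_y\ell_y(\hat w^z-w). \tag{4.4}$$

*The first sum.* The bracket vanishes if $N_y\cap\hat N_z=\emptyset$. Hence it is bounded by
$$C\kappa_y\mathbf 1_{|y-z|\le5R_y+14n_z}(R_y+R_y^z)^a\big(\Xi_z+\|w^z\|_{T,N_y\cup N_y^z}\big).$$
For any random radius $\varrho\preceq1$, we have $\|w^z\|_{T,Q_\varrho(y)}\le\sum_x\mathbf 1_{|x-y|\le\varrho+1}(E_x^z)^{1/2}$. The $L^q$ norm of this sum is at most $Cq^C\Lambda(2q)$. So the bracket has $L^q$ norm at most $Cq^C\Lambda(Cq)\kappa_y(1+|y-z|)^{-d-1}$. By (2.7), its contribution to (2.6) obeys the required bound.

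*The second sum.* Let $v\in\mathcal V\cap H^1(\mathbb R^d)$ solve $B(v,\cdot)=\sum_y\ell_y$. The second sum equals $B(v,\hat w^z-w)$. By Lemma 7, the sum of its squares over $z$ is at most
$$\sum_z\Xi_z^2\|v\|^2_{T,\hat N_z}=\sum_x\zeta_x\|v\|^2_{T,\square_x},\qquad \zeta_x:=\sum_z\Xi_z^2\mathbf 1_{\square_x\subset\hat N_z}.$$
The field $\zeta$ is stationary as a function of $(\omega,\omega')$, and $\|\zeta_0\|_q\le Cq^C\Lambda(Cq)^2$.

Put $\xi=(2r_*(x))^d\zeta_x^{1/\theta}$ on $\square_x$, and $\xi^*_x=\sup_{n\in\mathbb N}\langle\xi\rangle_{Q_n(x)}$. Since $Q_{r_*(x)}(x)$ is good,
$$\zeta_x\le(\mathcal M\xi)^\theta\le C(\xi_x^*)^\theta\quad\text{on }\square_x.$$
Wiener's maximal ergodic theorem states that $\|\xi_0^*\|_{t}\le C\|\xi|_{\square_0}\|_{t}$ for $t\ge2$, with $C=C(d)$. By Lemma 3, it follows that $\|(\xi_x^*)^\theta\|_{2q}\le Cq^C\Lambda(Cq)^2$. Lemma 6 applied to $v$, with $S$ given by (3.8), now yields
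$$\Big\|\sum_x\zeta_x\|v\|^2_{T,\square_x}\Big\|_q\le C\sum_x\|(\xi^*_x)^\theta\|_{2q}\|S_x\|_{2q}\le Cq^C\Lambda(Cq)^2\|\kappa\|_{\ell^2}^2.$$
Inequality (2.6) concludes the proof. ∎

## 5. Proof of Theorem A

**Step 1: $\Lambda(q)\le Cq^C$, uniformly in $T$.** For every $\delta'>0$ there are finitely many smooth vector fields $\psi_i$ such that, for all $u\in W^{1,s_-}(Q_3)$,
$$\|u-\langle u\rangle_{Q_3}\|_{L^{s_+}(Q_3)}\le\delta'\|\nabla u\|_{L^{s_-}(Q_3)}+\sum_i\Big|\int_{Q_3}\psi_i\cdot\nabla u\Big|.$$
Indeed, if this failed, compactness of the embedding $W^{1,s_-}\subset L^{s_+}$ would produce a nonzero function with mean zero and gradient zero.

Let $r$ be an integer, $Q=Q_r$ and $\mathcal E=\langle E\rangle_Q^{1/2}$. Rescale the inequality, insert it in (3.3), and use (3.4). For $\delta'$ small and $r\ge r_1$ with $r_1$ large, we obtain on the event $\{r_*\le r\}$
$$\mathcal E\le\tfrac12X+C\Big(Y+T^{-1/2}|\langle P\rangle_{3Q}|+\sum_i|\langle\psi_i(\cdot/r)\cdot\nabla P\rangle_{3Q}|\Big).$$
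The terms involving $P$ are bounded by finitely many sums of the kind treated in Lemma 8, with $\|\kappa\|_{\ell^1}\le C$ and $\|\kappa\|_{\ell^2}\le Cr^{-d/2}$. Also $Y\preceq1$.

Let $q\ge2$. Since $4Q$ is tiled by integer translates of $Q$, we have $\|X\|_q\le\|\mathcal E\|_q+\|Y\|_q$. By Lemma 3, $\|\mathcal E\mathbf 1_{r_*>r}\|_q\le Cq^Cr^{-d/2}\Lambda(2q)$. After absorbing $\frac12\|\mathcal E\|_q$, we get
$$\|\mathcal E\|_q\le Cq^C\big(1+r^{-d/2}\Lambda(Cq)\big).$$
Inserting this in (3.6) gives
$$\Lambda(q)\le Cq^C\big(r^{d/2}+r^{-\alpha/2}\Lambda(Cq)\big)\qquad(r\ge r_1).$$
Choose $r=r_1+\lceil\Lambda(Cq)^{2/(d+\alpha)}\rceil$. With $\sigma=d/(d+\alpha)<1$, we obtain $\Lambda(q)\le C_1q^{C_1}\Lambda(C_1q)^\sigma$ for all $q\ge1$.

The number $\Lambda_*=\sup_{q\ge1}q^{-C_1/(1-\sigma)}\Lambda(q)$ is finite by (4.1), and it satisfies $\Lambda_*\le C\Lambda_*^\sigma$. Hence $\Lambda_*\le C$.

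**Step 2: bounds uniform in $T$.** Step 1, (2.1) and (3.2) give
$$\|w\|_{H^1(\square_z)}+T^{1/2}\|\operatorname{div}w\|_{L^2(\square_z)}+\|p-P_z\|_{L^2(\mathcal B\cap\square_z)}\preceq1.$$
Lemma 8 now reads $\Phi-\mathbb E\Phi\preceq\|\kappa\|_{\ell^2}$.

The standard bound on effective resistances in $\mathbb Z^d$ [LP, Chapter 2] provides a finitely supported unit flow $(k_{y,i})$ from $0$ to $z$ with $\sum k_{y,i}^2\le C\mu(|z|)^2$. Since increments of $P$ have mean zero,
$$P_z-P_0=\sum_{y,i}k_{y,i}(P_{y+e_i}-P_y)\preceq\mu(|z|).$$

For $d=2$ put $\pi_T=(p-P_0)\mathbf 1_{\mathcal B}$. For $d\ge3$, average the last bound over $z\in Q_n$. At fixed $T$, the average of $P_z$ tends to $\mathbb EP_0$ as $n\to\infty$, by Lemma 8. Thus $P_0-\mathbb EP_0\preceq1$, and we put $\pi_T=(p-\mathbb EP_0)\mathbf 1_{\mathcal B}$, which is stationary. In both cases $(w_{j,T},\pi_T)$ satisfies (1.4) uniformly in $T$.

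**Step 3: the limit $T\to\infty$.** Along a subsequence, $(w_{j,T},\pi_T)$ converges weakly in $L^2(\mathbb P;H^1(Q_n)\times L^2(Q_n))$ for every $n$. The limit $(w_j,\pi_j)$ satisfies (1.4) by lower semicontinuity, and $w_j\in\mathcal H$. Identity (4.2) gives (1.2). By Mazur's lemma, suitable convex combinations converge almost surely in $H^1_{\rm loc}\times L^2_{\rm loc}$. Since $T^{-1}w_{j,T}\to0$, this gives (1.3) for all test fields simultaneously.

Uniqueness follows by testing (1.2) with the difference of two solutions. By (1.2), $A_{ij}=\mathbb E\int_{\square_0}\nabla w_i:\nabla w_j$. If $\xi\cdot A\xi=0$ for some $\xi\in\mathbb R^d$, then (1.2) gives $\mathbb E\int_{\square_0}\xi\cdot v=0$ for all $v\in\mathcal H$. But $v_i=\sum_zb_{z,i}$ belongs to $\mathcal H$, and
$$\mathbb E\int_{\square_0}v_i=\mathbb E\int b_{0,i}=-\mathbb E\int x\,(\rho_{e_i}-\rho_0)=-e_i.$$
So $\xi=0$, and $A$ is positive definite. ∎

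## 6. Proof of Theorem B

Extend $g$ to a smooth compactly supported field on $\mathbb R^d$. In the *compact case*, where $g$ has compact support in $\Omega$, extend it by zero. Put
$$L=1/\varepsilon,\quad D=L\Omega,\quad U=L^2u_\varepsilon(\varepsilon\,\cdot),\quad G=g(\varepsilon\,\cdot),\quad t(x)=1+\operatorname{dist}(x,D^c).$$
Let $\mathcal I=\{z:\square_z\cap D\neq\emptyset\}$. Set $\tau_z=\varepsilon\mu(L)+t(z)^{-d/2}$ in general, and $\tau_z=\varepsilon\mu(L)$ in the compact case. Since $d\ge2$, we have $\sum_{z\in\mathcal I}t(z)^{-d}\le CL^{d-1}$. Therefore
$$\sum_{z\in\mathcal I}\tau_z^2\le CL^d\tau^2. \tag{6.1}$$

Let $\mathcal G$ be the event that $R_z\le(L+|z|)^{1/2}$ for all $z$. Then $\mathbb P(\mathcal G^c)\le Ce^{-L^c}$, so $\mathbf 1_{\mathcal G^c}\preceq\varepsilon^k$ for every $k$. Poincaré's inequality in $D$ gives $\|U\|_{H^1}\le CL^{2+d/2}$, and $\|G_jw_j\|_{H^1(D)}\preceq L^{d/2}$. So $\mathcal G^c$ is negligible in (a). We work on $\mathcal G$ and omit its indicator.

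Call $z$ *exposed* if $N_z\not\subset D$. Let $Z\supset D^c$ be the union of the cubes $N_z$ over all exposed $z$. On $\mathcal G$, the set $Z\cap D$ lies within distance $CL^{1/2}$ of $\partial D$.

### Step 1: vector potentials

For a matrix field we write $(\operatorname{div}\Theta)_i=\partial_k\Theta_{ik}$. This vector field is divergence-free when $\Theta$ is skew.

*The Darcy velocity.* There is a smooth skew field $\Psi$ on $\overline\Omega$ with $\Psi=0$ on $\partial\Omega$ and $\operatorname{div}\Psi=Ag$ near $\partial\Omega$. To see this, write the closed $(d-1)$-form associated with $Ag$ as $ds\wedge\beta_s+\alpha_s$ in a collar $[0,s_1)\times\partial\Omega$. Closedness gives $\partial_s\alpha_s=d_{\partial\Omega}\beta_s$, and the boundary condition gives $\alpha_0=0$. So the form equals $d\int_0^s\beta_{s'}\,ds'$, and we cut this primitive off away from the boundary. Let $\Psi_L=L\Psi(\varepsilon\,\cdot)$, extended by zero. Then $|\Psi_L|\le Ct$.

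*The mean corrector.* The field $\mathbb Ew_j-Ae_j$ is periodic, divergence-free and of mean zero. By Fourier series it equals $\operatorname{div}\sigma_j$ for a periodic skew $\sigma_j\in H^1_{\rm loc}$.

*The fluctuation.* Let $w_j^\circ=w_j-\mathbb Ew_j$ and $F=G_jw_j^\circ$. Let $\Gamma$ be the fundamental solution of $\Delta$. Then $F=\operatorname{div}\Sigma+\nabla\psi$, where
$$\Sigma_{ik}=\partial_k\Gamma*F_i-\partial_i\Gamma*F_k,\qquad \nabla\psi=\nabla\Gamma*(\nabla G_j\cdot w_j^\circ).$$
For all $z$,
$$\|\nabla\Sigma\|_{L^2(\square_z)}\preceq1,\qquad\|\Sigma\|_{L^2(\square_z)}\preceq\mu(L),\qquad\|\nabla\psi\|_{L^2(\square_z)}\preceq\varepsilon\mu(L). \tag{6.2}$$
To prove this, split $w_j^\circ$ into its parts inside and outside $Q_3(z)$. For the inner part, use the first bound in (1.4), together with Young's inequality or the $L^2$-boundedness of convolution with $\nabla^2\Gamma$. For the outer part, apply the third bound in (1.4) at each point of $\square_z$. On any subset of $\{|y|\ge1\}$ of volume at most $CL^d$, the kernels $|y|^{-d}$ and $|y|^{1-d}$ have $L^2$ norms at most $C$ and $C\mu(L)$ respectively.

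Let $k$ be a smooth probability density supported in $Q_1$, and set
$$\Sigma^\flat(x)=\int\Sigma(x-t(x)y)\,k(y)\,dy.$$
Since $t$ is Lipschitz, $\nabla\Sigma^\flat(x)$ is the integral of $\nabla\Sigma$ against a deterministic kernel of $L^2$ norm at most $Ct(x)^{-d/2}$. The map $F\mapsto\nabla\Sigma$ is bounded on $L^2$, so we can transfer it to the kernel and apply (1.4). This proves the first of the bounds
$$\|\nabla\Sigma^\flat\|_{L^2(\square_z)}\preceq t(z)^{-d/2},\qquad\|\Sigma-\Sigma^\flat\|_{L^2(\square_z)}\preceq t(z)^{1+d/2}. \tag{6.3}$$
The second follows from (6.2) and Poincaré's inequality on $Q_{Ct(z)}(z)$. Subtracting $\Sigma^\flat$ below is what avoids a logarithm when $d=2$.

### Step 2: two approximations

In general, let $\eta=\min(1,\operatorname{dist}(\cdot,Z))$. In the compact case, take instead $\eta=\eta_0(\varepsilon\,\cdot)$, where $\eta_0\in C_c^\infty(\Omega)$ equals $1$ near $\operatorname{supp}g$, and replace $\Psi$ and $\Sigma^\flat$ by $0$.

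In both cases, for small $\varepsilon$, $\eta$ vanishes on $Z$. It equals $1$ on the support of the divergence-free field $\mathbf 1_D(AG-\operatorname{div}\Psi_L)$. Put $\Theta=\Psi_L+G_j\sigma_j+\Sigma-\Sigma^\flat$ and
$$W=\widetilde{(\eta G_j)}\,w_j,\qquad W_0=\mathbf 1_D(AG-\operatorname{div}\Psi_L)+\operatorname{div}(\eta\Theta).$$
Then $W\in\mathcal V$ and $\operatorname{div}W_0=0$. Both fields vanish on $Q_1(z)$ for every exposed $z$. By Step 1,
$$W_0-G_jw_j=(\eta-1)G_jw_j+\eta(\sigma_j\nabla G_j-\nabla\psi-\operatorname{div}\Sigma^\flat)+\Theta\nabla\eta.$$
We claim that
$$\|W-G_jw_j\|_{H^1(\square_z)}+\|W_0-G_jw_j\|_{L^2(\square_z)}\preceq\tau_z\qquad(z\in\mathcal I). \tag{6.4}$$

In the compact case $\eta G=G$ and $|\nabla\eta|\le C\varepsilon$, so the claim follows from (2.5) and (6.2).

In general, let $\chi_z$ be the indicator of the event that $\eta\not\equiv1$ on $N_z$. On this event some exposed $y$ satisfies $\operatorname{dist}(N_y,N_z)\le1$. Hence, for every fixed $l$,
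$$\chi_z\le\sum_y\mathbf 1_{t(z)+|y-z|\le C(R_y+R_z)}\preceq t(z)^{-l}.$$
By (2.5), the first norm in (6.4) is at most $CR_z(\varepsilon+\chi_z)\sum_j\|w_j\|_{H^1(\square_z)}$. For the second norm, use $|\eta-1|+|\nabla\eta|\le C\chi_z$ on $\square_z$, the bound $\|\Theta\|_{L^2(\square_z)}\preceq t(z)^{1+d/2}$, and (6.2)–(6.3). This proves (6.4).

### Step 3: correcting the divergence

Let $u=\operatorname{div}W=\operatorname{div}(W-W_0)$. It vanishes off $\mathcal B$ by (2.4), and $\|u\|_{L^2(\square_z)}\preceq\tau_z$ by (6.4). Set
$$m_z=\int H_zu,\qquad \iota_{z,i}=\int H_{z,i}(W-W_0)_i.$$
Integration by parts gives $m_z=\sum_i(\iota_{z,i}-\iota_{z-e_i,i})$. Therefore
$$\sum_zm_z\rho_z=-\sum_{z,i}\iota_{z,i}\operatorname{div}b_{z,i}.$$
Lemma 1 gives backbone fields $b_z$ in $N_z$ with $\operatorname{div}b_z=H_zu-m_z\rho_z$. Define
$$V=W-\sum_z\Big(b_z-\sum_i\iota_{z,i}b_{z,i}\Big).$$
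Then $\operatorname{div}V=0$. Exposed $z$ contribute nothing to the sum, so $V\in\mathcal V\cap H^1_0(D)$. By (2.3), (6.4) and (6.1),
$$\|V-G_jw_j\|_{H^1(D)}\preceq L^{d/2}\tau. \tag{6.5}$$

### Step 4: the velocity

Let $\varphi\in\mathcal V\cap H^1_0(D)$ satisfy $\operatorname{div}\varphi=0$ off $\mathcal B$. By (2.4), we may test (1.3) with $\tilde G_j\varphi$. Summing over $j$ gives
$$\int\nabla(G_jw_j):\nabla\varphi-\tilde G_j\pi_j\operatorname{div}\varphi-G\cdot\varphi=\mathcal L(\varphi), \tag{6.6}$$
where
$$\begin{aligned}\mathcal L(\varphi)=\int&\big[(G_j-\tilde G_j)\nabla w_j+w_j\otimes\nabla G_j\big]:\nabla\varphi-\nabla w_j:(\varphi\otimes\nabla\tilde G_j)\\&+(\pi_j\nabla\tilde G_j+\tilde G-G)\cdot\varphi.\end{aligned}$$
By (2.5) and (1.4),
$$|\mathcal L(\varphi)|\le\sum_{z\in\mathcal I}\lambda_z\|\varphi\|_{H^1(\square_z)},\qquad\lambda_z\preceq\varepsilon\mu(L).$$

Take $\varphi=U-V$. This field is divergence-free, so $\int\nabla U:\nabla\varphi=\int G\cdot\varphi$. Thus
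$$\|\nabla\varphi\|_{L^2}^2=-\mathcal L(\varphi)+\int\nabla(G_jw_j-V):\nabla\varphi.$$
By (2.3), $|\mathcal L(\varphi)|\le C(\sum_{z\in\mathcal I}R_z^a\lambda_z^2)^{1/2}\|\nabla\varphi\|_{L^2}$. With (6.5), this gives $\|\nabla\varphi\|_{L^2}\preceq L^{d/2}\tau$.

Let $\mathcal R=U-G_jw_j$. Using (2.3) and (6.5) once more, we obtain
$$\|\nabla\mathcal R\|_{L^2(D)}+\Big(\sum_{z\in\mathcal I}R_z^{-a}\|\mathcal R\|^2_{L^2(\square_z\cap D)}\Big)^{1/2}\preceq L^{d/2}\tau. \tag{6.7}$$
Hölder's inequality yields $\|\mathcal R\|_{L^s(D)}\preceq L^{d/s}\tau$ for $s<2$. For $s=2$, use $\max_{z\in\mathcal I}R_z\preceq(\log L)^C$. Rescaling proves (a).

### Step 5: the pressure

The pressure $p_\varepsilon$ exists in $\Omega\setminus\varepsilon O$ by de Rham's theorem. It is square integrable on every open box contained in that set, because its gradient is in $H^{-1}$ there. On $\mathcal B\cap D$ put
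$$\varpi=L(p_\varepsilon-\bar p)(\varepsilon\,\cdot)-\tilde G_j\pi_j.$$
Subtracting (6.6) from the rescaled equation (1.1) gives
$$\int\varpi\operatorname{div}b=\int\nabla\mathcal R:\nabla b+\mathcal L(b)$$
for all backbone fields $b$ in $D$.

Let $D'=L\Omega'$, and let $P$ now be the coarse version of $\varpi$. For small $\varepsilon$, every cell $\square_z$ meeting $D'$ has $N_z\subset D$. For these $z$, Lemma 2 gives
$$\begin{aligned}\gamma_z&:=\|\nabla P\|_{L^\infty(\square_z)}+\|\varpi-P\|_{L^2(\mathcal B\cap\square_z)}\\&\le CR_z^a\Big(\|\nabla\mathcal R\|^2_{L^2(N_z)}+\sum_{\square_y\subset N_z}\lambda_y^2\Big)^{1/2}.\end{aligned}$$
By (2.2), (6.7) and Hölder's inequality, $\|(\gamma_z)\|_{\ell^{s_-}}\preceq L^{d/s_-}\tau$. The Sobolev–Poincaré inequality then gives
$$\|P-\langle P\rangle_{D'}\|_{L^2(D')}\preceq L^{1+d/2}\tau.$$
The norms $\|\varpi-P\|_{L^2(\mathcal B\cap D')}\le\|(\gamma_z)\|_{\ell^{s_-}}$ and $\|\tilde G_j\pi_j\|_{L^2(D')}\preceq L^{d/2}\mu(L)$ obey the same bound. Rescaling proves (b).

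### Step 6: sharpness

The law of the Poisson medium is invariant under all translations of $\mathbb R^d$. By uniqueness in (4.1), $\mathbb Ew_{j,T}$ is constant, so $\mathbb Ew_j\equiv Ae_j$. Hence $h=\mathbb E\mathcal R_\varepsilon$ has trace $-Ag$ on $\partial\Omega$.

Apply the inequality $(\mathbb EX)^2\le\mathbb ER_z^a\;\mathbb E[R_z^{-a}X^2]$ in each cell. With (6.7), it gives $\|h\|_{L^2(\Omega)}\le C\sqrt\varepsilon$. The trace inequality
$$\|Ag\|^2_{L^2(\partial\Omega)}\le C\|h\|_{L^2(\Omega)}\|h\|_{H^1(\Omega)}$$
then forces $\mathbb E\|\nabla\mathcal R_\varepsilon\|_{L^2}\ge\|\nabla h\|_{L^2}\ge c\varepsilon^{-1/2}$ for small $\varepsilon$. This proves (c). ∎

## 7. Verification of (H)

### Non-percolating obstacles

Let $O_m$ be the union of the voxels that meet $O$. Suppose that:

* $O\cap\square_0$ depends on finitely many $\omega_z$ and has positive measure with positive probability;
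* the diameter of the component of $O_m$ containing any given voxel has a stretched exponential tail.

Separated particles satisfy these conditions for large $m$. For Poisson balls, let $\omega_z$ be the point configuration in $\square_z$, translated to $\square_0$. The set $O_m$ is contained in the union of the balls with the same centres and radius $1+\sqrt d/m$. This union is subcritical once $\lambda(1+\sqrt d/m)^d<\lambda_c$. Subcritical clusters of balls of fixed radius have diameters with exponential tails [MR, DRT]. So both conditions hold.

For a component $K$ of $O_m$, define its *hull* $\hat K$ as the union of the voxels that cannot be joined to infinity by a chain using no voxel of $K$. The hull is connected and lies in the bounding box of $K$. The *moat* of $K$ consists of the voxels not in $\hat K$ that touch $K$. Any two voxels of the moat are joined by a chain in the moat [Ke, Lemma 2.23], [Ti].

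Every voxel outside $\hat K$ that touches $\hat K$ belongs to the moat. Indeed, follow a chain into $\hat K$ among the voxels containing the point of contact; the first voxel of $\hat K$ on this chain lies in $K$. Consequently, a connected union of voxels that is disjoint from $K$ is either contained in $\hat K$ or disjoint from it.

It follows that two hulls are either nested or disjoint. If $K'\subset\hat K$, then $\hat K'\subset\hat K$, and symmetrically. If neither inclusion holds, then $\hat K$ is disjoint from $K'$ and is not contained in $\hat K'$, so it is disjoint from $\hat K'$.

By a union bound, the probability that $Q_n$ meets a hull of diameter at least $n/2$ is at most $Ce^{-n^c}$. In particular, almost surely every hull lies in a maximal one.

Let $\mathcal B$ be the union of the voxels that belong to no hull. Moats of maximal hulls lie in $\mathcal B$, and each pocket lies in a single maximal hull. A chain in $Q_n$ between two backbone voxels can be rerouted along the moats of the maximal hulls it enters. So, for large $n$, the cube $Q_n$ is regular provided that it meets no hull of diameter at least $n/2$ and $|O\cap Q_n|\ge1$. The last condition fails with exponentially small probability, by finite-range dependence.

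Finally, resampling $\omega_0$ changes only those components of $O_m$ that meet a fixed cube, in either medium. The backbone changes only within their hulls. This proves (H).

### Site percolation

Take $m=1$. Let $\mathcal B$ be the union of the cells of the infinite cluster, and let $O$ be the union of all other cells. There are no pockets. For $p>p_c$, each of the following events has probability at most $Ce^{-cn}$ (see [PP] and [Gr, Chapters 7–8]):

* $Q_n$ contains no cell of the infinite cluster;
* the configuration restricted to $Q_{2n}$ has two distinct open clusters of diameter at least $n$;
* a given site lies in a finite open cluster of diameter at least $n$.

The first two bounds, together with $p<1$, control the probability that $Q_n$ is not regular. Changing $\omega_0$ changes the infinite cluster at most by the site $0$ and by the finite clusters adjacent to $0$ in the configuration where $0$ is closed. So the third bound controls $I_0$. This proves (H). ∎
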